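\documentclass[11pt]{amsart}
\usepackage[top=2.5cm, bottom=2.5cm, left=3cm, right=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Sp}{\mathcal S_p}
\newcommand{\ttau}{\widetilde\tau}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Noncommutative sharp Burkholder and Riesz inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

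\begin{document}
\begin{abstract}
We prove that martingale transforms on noncommutative $L_p$-spaces satisfy
Burkholder's inequality with the classical constant $p^*-1$, where
$p^*=\max(p,p/(p-1))$. In particular, the UMD constant of the Schatten class
$\mathcal S_p$ is $p^*-1$. The proof rests on a multiplicative version of
Cuculescu's construction and on the Fuglede--Kadison determinant. We deduce
that $p^*-1$ is also the best constant in Krein's problem on Lipschitz
functions of self-adjoint operators. By a separate argument we prove the
conjecture of Gohberg and Krein that the Hilbert transform of
$\mathcal S_p$-valued functions has norm $\cot(\pi/2p^*)$. These results give
exact norms of first and second order Riesz transforms on quantum euclidean
spaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction and main result}
Let $(f_n)$ be a scalar martingale with differences $df_n$. In 1984,
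Burkholder \cite{Bur84} found the sharp form of his inequality for martingale
transforms:
\begin{equation}\label{classical}
 \Big\|\sum_{n=1}^N\varepsilon_n\,df_n\Big\|_p\le(p^*-1)\norm{f_N}_p,
 \qquad |\varepsilon_n|\le1,\quad 1<p<\infty,
\end{equation}
where $p^*=\max(p,p/(p-1))$; see \cite{Bur88} for complex coefficients.
Together with Pichorides' constant for the Hilbert transform \cite{Pic72} and
Beckner's constant for the Fourier transform \cite{Bec75}, this is one of the
basic sharp constants of harmonic analysis.

Qiu and Xiong \cite{QX26} recently showed that Beckner's constant does not
change when the target space $L_{p'}(\R^d)$ is replaced by the noncommutative
$L_{p'}$-space of a quantum euclidean space. Wu and Yang \cite{WY26} then
treated large classes of Lie groups. This raises the question whether the
constants of Burkholder and Pichorides also survive the passage from functions
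to operators. There is no general principle of this kind: the constant in
Doob's maximal inequality, for instance, changes its order of growth
\cite{JX05}.

The UMD property of the Schatten classes goes back to the 1980s
\cite{Bou86,BGM86}. Pisier and Xu \cite{PX97} proved \eqref{classical}, with
some constant, for martingales with respect to noncommutative filtrations.
Randrianantoanina \cite{Ran02} proved the weak type $(1,1)$ estimate and
showed that the constant is of order $p^*$; see \cite{JOW18} for later
developments. To our knowledge, its exact value was not known for any
$p\ne2$, even for matrix-valued dyadic martingales.

Let $\M$ be a von Neumann algebra with a faithful normal semifinite trace
$\tau$. Our main result is

\begin{theorem}\label{main}
Let $1<p<\infty$, and let $(x_n)_{1\le n\le N}$ be a martingale in $L_p(\M)$
with respect to any filtration of $\M$. For all complex numbers
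$|\varepsilon_n|\le1$,
\[
 \Big\|\sum_{n=1}^N\varepsilon_n\,dx_n\Big\|_p\le(p^*-1)\norm{x_N}_p .
\]
The constant $p^*-1$ is sharp. In particular, the $\mathrm{UMD}_p$ constant
of every nonzero space $L_p(\M)$ equals $p^*-1$.
\end{theorem}

\subsection{Proof strategy}
As in \cite{QX26}, we connect the two sides of the inequality by a monotone
quantity. Take $\tau$ finite and, for simplicity, $x_N$ self-adjoint and
$\varepsilon_n=\pm1$. Let $y_n=\sum_{k\le n}\varepsilon_k\,dx_k$. For an
invertible contraction $G$, put
\begin{equation}\label{intro-V}
 V_n(G)=\tfrac12\norm{Gx_nG^*}_2^2-\tfrac12\norm{Gy_nG^*}_2^2
 +2\tau\big((1-G^*G)|x_N|\big)+\tau(\log G^*G).
\end{equation}
We construct adapted weights $G_0=1,G_1,\dots,G_N$ such that
\[
 0=V_0(G_0)\le V_1(G_1)\le\dots\le V_N(G_N),\qquad \norm{G_nx_nG_n^*}\le1 .
\]
The construction is modelled on Cuculescu's projections \cite{Cuc71}, which
are the main tool in \cite{Ran02}. Cuculescu discards the part of the space on
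which the martingale is large. We rescale that part instead, multiplying $G$
on the left by $\min(1,|a|^{-1})^{1/2}$ with $a=G(x_n\pm y_n)G^*$. The weight
then remains invertible, and the total amount of rescaling is recorded by
$\tau(\log G^*G)$, the logarithm of a Fuglede--Kadison determinant.

The determinant is also what allows us to remove the weight at the end. The
singular values of $GyG^*$ are at most those of $y$, and the total loss on the
logarithmic scale is exactly $-\tau(\log G^*G)$, whether or not $G$ commutes
with $y$. We obtain a family of inequalities
$\tau\psi(|y_N|)\le\tau\phi(|x_N|)$ with explicit $\psi$ and $\phi$. One of
them, integrated over all scales, gives the constant $p^*-1$ for $p<2$.

The form of \eqref{intro-V} comes from the scalar theory. For numbers, the
maximum of \eqref{intro-V} over $G^{-2}\ge\max(1,|x|)$ is attained at
$G^{-2}=\max(1,|x|+|y|)$, which is the variable in Burkholder's special
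function \cite{Bur88}. Integrating a simpler inequality over scales is also a
known device there \cite{Ose12}.

\subsection{Operator Lipschitz functions and singular integrals}
M.~G.~Krein asked whether a Lipschitz function of a self-adjoint operator is
Lipschitz in the norm of the Schatten class $\Sp$. Potapov and Sukochev
\cite{PS11} proved this for $1<p<\infty$. Caspers, Montgomery-Smith, Potapov
and Sukochev \cite{CMPS14} showed that the best constant is of order
$p^2/(p-1)$. Theorem~\ref{main} gives its value.

\begin{theorem}\label{lipschitz}
Let $1<p<\infty$ and let $f:\R\to\C$ be Lipschitz. If $A,B$ are self-adjoint
operators on a separable Hilbert space and $A-B\in\Sp$, then
\[
 \norm{f(A)-f(B)}_p\le(p^*-1)\Lip(f)\norm{A-B}_p .
\]
The same inequality holds for self-adjoint $A,B\in L_p(\M)$. The constant is
sharp, already for real $f$ and finite matrices.
\end{theorem}

A Volterra operator is a compact operator with spectrum $\{0\}$. By Matsaev's
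theorem, its imaginary part is in $\Sp$ whenever its real part is. Gohberg and
Krein \cite[Chapter III]{GK70} found the best constant when $p^*$ is a power
of $2$ and conjectured its value in general; see also \cite{NR11}. We prove
their conjecture.

\begin{theorem}\label{hilbert}
Let $1<p<\infty$. The Hilbert transform has norm $\cot(\pi/2p^*)$ on
$L_p(\T;\Sp)$ and on $L_p(\R;\Sp)$. Every Volterra operator $Z$ with
$\Rea Z\in\Sp$ satisfies
\[
 \norm{\Ima Z}_p\le\cot\Big(\frac{\pi}{2p^*}\Big)\norm{\Rea Z}_p ,
\]
and this constant is sharp.
\end{theorem}

The proof is independent of Theorem~\ref{main}. It joins Pichorides'
subharmonic function to Hein\"avaara's theorem \cite{Hei25} on planes in
$\Sp$, by means of the Phragm\'en--Lindel\"of principle.

Finally we return to the quantum euclidean spaces $\R^d_\theta$ of
\cite{QX26}. Let $R_j$ be the Fourier multiplier with symbol $-i\xi_j/|\xi|$.

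\begin{theorem}\label{riesz}
Let $1<p<\infty$. For every real skew-symmetric $d\times d$ matrix $\theta$,
the operator $R_j$ has norm $\cot(\pi/2p^*)$ on $L_p(\R^d_\theta)$. If
$d\ge2$, then $R_1^2-R_2^2$ has norm $p^*-1$.
\end{theorem}

Two related questions are not settled here. We do not prove
Theorem~\ref{hilbert} for general von Neumann algebras. We also do not know
whether the triangular projection on $\Sp$ has the norm $1/\sin(\pi/p)$ of the
scalar Riesz projection \cite{HV00}.

\medskip
\noindent{\bf Organization.}
Section~\ref{sec-pre} fixes the notation and proves the determinant estimate.
Section~\ref{sec-trunc} contains the two trace inequalities on which the
construction depends. In Section~\ref{sec-main} we construct the weights and
prove Theorem~\ref{main}. Sections~\ref{sec-lip}, \ref{sec-hil} and
\ref{sec-qes} contain the proofs of Theorems~\ref{lipschitz}, \ref{hilbert}
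and~\ref{riesz}.

From now on $1<p<\infty$ and $q=p/(p-1)$. A norm without a subscript is the
operator norm.

\section{Martingales and determinants}\label{sec-pre}

\subsection{Noncommutative martingales}
The space $L_p(\M)$ carries the norm $\norm{x}_p=\tau(|x|^p)^{1/p}$. A
filtration is an increasing sequence $\M_1\subset\M_2\subset\cdots$ of von
Neumann subalgebras, containing the unit of $\M$, on which $\tau$ is
semifinite. Let $E_n$ be the trace-preserving conditional expectation onto
$\M_n$. A finite martingale is a sequence $x_n=E_nx_N$, $1\le n\le N$. We put
$x_0=0$ and $dx_n=x_n-x_{n-1}$.

For the rest of this section and in Section~\ref{sec-trunc}, we assume that
$\tau(1)<\infty$. The generalized singular values $\mu_t(x)$ of $x\in\M$
satisfy \cite{FK86}
\begin{equation}\label{mu}
 \tau f(|x|)=\int_0^{\tau(1)}f(\mu_t(x))\,dt,\qquad
 \mu_t(axb)\le\norm a\,\norm b\,\mu_t(x)
\end{equation}
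for continuous $f$. For invertible $a,b\in\M$, the multiplicativity of the
Fuglede--Kadison determinant \cite{FK52,HS07} reads
\begin{equation}\label{det}
 \tau\log|ab|=\tau\log|a|+\tau\log|b|,\qquad \tau\log|a^*|=\tau\log|a| .
\end{equation}

\subsection{A determinant estimate}
For an invertible contraction $G\in\M$, put
\[
 L(G)=-\tau\log(G^*G)\ge0 .
\]

\begin{lemma}\label{lem:det}
Let $c\ge0$, and let $\varphi:[0,\infty)\to\R$ be continuous with
\[
 \varphi(t)-\varphi(s)\le c\log(t/s),\qquad 0<s\le t .
\]
For every self-adjoint $y\in\M$ and every invertible contraction $G\in\M$,
\[
 \tau\varphi(|y|)\le\tau\varphi(|GyG^*|)+cL(G).
\]
\end{lemma}

\begin{proof}
Both sides are norm continuous in $y$. Replacing $y$ by
$y+\delta(1_{[0,\infty)}(y)-1_{(-\infty,0)}(y))$ and letting $\delta\to0^+$,
we may assume that $y$ is invertible. By \eqref{mu},
$0<\mu_t(GyG^*)\le\mu_t(y)$ for $0<t<\tau(1)$. Hence
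\[
 \tau\varphi(|y|)-\tau\varphi(|GyG^*|)
 \le c\int_0^{\tau(1)}\log\frac{\mu_t(y)}{\mu_t(GyG^*)}\,dt
 =c\big(\tau\log|y|-\tau\log|GyG^*|\big).
\]
The last expression is $cL(G)$ by \eqref{det}.
\end{proof}

\section{A truncation inequality}\label{sec-trunc}

The first lemma will show that rescaling the weight does not decrease
\eqref{intro-V}. The operator $r$ in it commutes with $a$, but no commutation
is assumed between $a$, $b$ and $w$.

\begin{lemma}\label{lem:trunc}
Let $a,b,w\in\M$ be self-adjoint with $-2w\le a+b\le2w$. Suppose that
$\norm b\le1$ or $\norm{a+b}\le2$. Put $r=\max(1,|a|)^{-1}$. Then
\begin{equation}\label{trunc}
 \tfrac12\tau(rarb)+2\tau((1-r)w)+\tau(\log r)\ge\tfrac12\tau(ab).
\end{equation}
\end{lemma}

\begin{proof}
Put
\[
 m=\max(1,|a|),\qquad j=1_{(1,\infty)}(a)-1_{(-\infty,-1)}(a),\qquad
 k=\frac{(m-1)^2}{2m}.
\]
These are functions of $a$. The operators $1-r$ and $k$ are positive and
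vanish on the spectral subspace $\{|a|\le1\}$. On its complement, $j$ is a
symmetry and $a=jm$.

We pair the inequality $2w\ge a+b$ with the positive operator
$(1-r)1_{(1,\infty)}(a)$, and the inequality $2w\ge-(a+b)$ with
$(1-r)1_{(-\infty,-1)}(a)$. Adding the results gives
\[
 2\tau((1-r)w)\ge\tau\big((1-r)j(a+b)\big)=\tau(m-1)+\tau((1-r)jb).
\]
By functional calculus,
\[
 \tfrac12rar-\tfrac12a+(1-r)j
 =\Big(\frac1{2m}-\frac m2+1-\frac1m\Big)j=-kj .
\]
The left side of \eqref{trunc} minus the right side is therefore at least
\[
 \tau(m-1-\log m)-\tau(kjb).
\]

We claim that $\tau(kjb)\le\tau(k)$. This is clear if $\norm b\le1$. If
$\norm{a+b}\le2$, then
\[
 \tau(kjb)=\tau(kj(a+b))-\tau(km)\le2\tau(k)-\tau(km)\le\tau(k).
\]
It remains to observe that
\[
 m-1-\log m-k=\tfrac12(m-m^{-1})-\log m=\sinh(\log m)-\log m\ge0 .\qedhere
\]
\end{proof}

The second lemma will be used at the terminal time. For $t\ge0$ put
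\[
 h(t)=\tfrac12\min(t,1)^2+(t-1)_+,\qquad\text{so that}\quad h'(t)=\min(t,1).
\]

\begin{lemma}\label{lem:huber}
Let $a,w\in\M$ be self-adjoint, with $\norm a\le1$ and $-w\le a\le w$. Then
$\frac12\tau(a^2)\le\tau h(w)$.
\end{lemma}

\begin{proof}
Note that $w\ge0$. We have
$\tau(a^2)=\tau(a_+a)-\tau(a_-a)\le\tau(|a|w)$. Write
$w=\min(w,1)+(w-1)_+$. The Cauchy--Schwarz inequality and $\norm a\le1$ give
\[
 \tau(|a|w)\le\tfrac12\tau(a^2)+\tfrac12\tau\big(\min(w,1)^2\big)
 +\tau\big((w-1)_+\big)=\tfrac12\tau(a^2)+\tau h(w).\qedhere
\]
\end{proof}

\section{Monotonicity of the weighted functional}\label{sec-main}

\subsection{Auxiliary results}\label{sec-aux}
In this subsection $\tau$ is finite, $(x_n)_{1\le n\le N}$ is a martingale
with $x_N\in\M$, and $|\varepsilon_n|=1$. Put
$y_n=\sum_{k\le n}\varepsilon_k\,dx_k$.

As in \cite[Section 3]{QX26}, we pass to self-adjoint $2\times2$ matrices. Let
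$\N_n=M_2(\M_n)$ and $\ttau=\Tr_2\otimes\tau$, and put
\[
 X_n=\begin{pmatrix}0&x_n\\x_n^*&0\end{pmatrix},\qquad
 Y_n=\begin{pmatrix}0&y_n\\y_n^*&0\end{pmatrix},\qquad
 u_n=\begin{pmatrix}\varepsilon_n&0\\0&1\end{pmatrix}.
\]
Then $dY_n=u_n\,dX_n\,u_n^*$. Let $P=|X_N|$, and let $P_n$ be the conditional
expectation of $P$ onto $\N_n$. Since $-P\le X_N\le P$,
\begin{equation}\label{dom}
 -P_n\le X_n\le P_n,\qquad 1\le n\le N .
\end{equation}

By a \emph{weight} we mean an invertible contraction $G\in\N_N$ which is a
diagonal $2\times2$ matrix. Weights commute with every $u_n$. For
$0\le n\le N$ define
\begin{equation}\label{V}
 V_n(G)=\tfrac12\norm{GX_nG^*}_2^2-\tfrac12\norm{GY_nG^*}_2^2
 +2\ttau\big((1-G^*G)P\big)-L(G),
\end{equation}
where the norms and $L$ refer to $\ttau$.

\begin{lemma}\label{lem:mart}
We have $V_1(1)=0$. If $n\ge2$ and $G\in\N_{n-1}$ is a weight, then
$V_n(G)=V_{n-1}(G)$.
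\end{lemma}

\begin{proof}
The first assertion holds because $Y_1=u_1X_1u_1^*$. For the second,
$G^*GX_{n-1}G^*G$ belongs to $\N_{n-1}$ and is thus orthogonal to $dX_n$.
Hence
\[
 \norm{GX_nG^*}_2^2=\norm{GX_{n-1}G^*}_2^2+\norm{G\,dX_n\,G^*}_2^2 .
\]
The same identity holds for $Y$. Since $G$ commutes with $u_n$, the operators
$G\,dX_n\,G^*$ and $G\,dY_n\,G^*$ have the same $L_2$-norm.
\end{proof}

\begin{lemma}\label{lem:step}
Let $1\le n\le N$, let $G\in\N_n$ be a weight, and let $u$ be one of
$u_1,\dots,u_N$. For either choice of sign, put
\[
 a=G(X_n\pm u^*Y_nu)G^*,\qquad b=G(X_n\mp u^*Y_nu)G^* .
\]
Suppose that $\norm b\le1$ or $\norm{GX_nG^*}\le1$. Let
$r=\max(1,|a|)^{-1}$. Then $G'=r^{1/2}G$ is a weight in $\N_n$, and
\[
 V_n(G')\ge V_n(G),\qquad \norm{G'(X_n\pm u^*Y_nu)G'^*}\le1 .
\]
\end{lemma}

\begin{proof}
The matrix $a$ is off-diagonal, so $a^2$ and $r$ are diagonal. Thus $G'$ is a
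weight in $\N_n$. The last assertion says that $\norm{r^{1/2}ar^{1/2}}\le1$,
which is clear.

Both $G$ and $G'$ commute with $u$, so we may replace $Y_n$ by $u^*Y_nu$ in
$V_n(G)$ and $V_n(G')$. For self-adjoint $S,T$ we have
$\ttau(S^2-T^2)=\ttau((S+T)(S-T))$. The first two terms of \eqref{V} therefore
add up to $\frac12\ttau(ab)$ at $G$, and to $\frac12\ttau(rarb)$ at $G'$.
Put $w=GP_nG^*$. Since $G^*G-G'^*G'=G^*(1-r)G$ belongs to $\N_n$, the third
term increases by $2\ttau((1-r)w)$. By \eqref{det},
$L(G')=L(G)-\ttau(\log r)$. Altogether,
\[
 V_n(G')-V_n(G)=\tfrac12\ttau(rarb)-\tfrac12\ttau(ab)
 +2\ttau((1-r)w)+\ttau(\log r).
\]
Finally $a+b=2GX_nG^*$, so \eqref{dom} gives $-2w\le a+b\le2w$. By
Lemma~\ref{lem:trunc}, the difference is nonnegative.
\end{proof}

\begin{proposition}\label{prop:weights}
There are weights $G_n\in\N_n$, $1\le n\le N$, such that
\[
 0\le V_1(G_1)\le\dots\le V_N(G_N),\qquad \norm{G_nX_nG_n^*}\le1 .
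\]
\end{proposition}

\begin{proof}
Put $G_0=1$, so that $V_0(G_0)=0$, and suppose that $G_{n-1}$ has been
constructed. Because $dY_n=u_n\,dX_n\,u_n^*$, the operator
\[
 B=X_n-u_n^*Y_nu_n=X_{n-1}-u_n^*Y_{n-1}u_n
\]
does not change at time $n$. We first make it a contraction in the weighted
sense. If $n=1$, then $B=0$ and we take $G'=1$. If $n\ge2$, we apply
Lemma~\ref{lem:step} at time $n-1$, with $G=G_{n-1}$, $u=u_n$ and the lower
sign. Its hypothesis holds because $\norm{G_{n-1}X_{n-1}G_{n-1}^*}\le1$. The
resulting weight $G'$ lies in $\N_{n-1}$. In both cases, using
Lemma~\ref{lem:mart},
\[
 \norm{G'BG'^*}\le1,\qquad V_n(G')=V_{n-1}(G')\ge V_{n-1}(G_{n-1}).
\]

Now put $A=X_n+u_n^*Y_nu_n$ and apply Lemma~\ref{lem:step} at time $n$, with
$G=G'$, $u=u_n$ and the upper sign. This time the hypothesis holds because
$b=G'BG'^*$ is a contraction. We obtain a weight $G_n=r^{1/2}G'\in\N_n$ with
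$V_n(G_n)\ge V_n(G')$ and $\norm{G_nAG_n^*}\le1$. Also
$\norm{G_nBG_n^*}\le1$, since $\norm r\le1$. As $X_n=(A+B)/2$, we conclude
that $\norm{G_nX_nG_n^*}\le1$.
\end{proof}

\subsection{Main result}
For $0<\kappa\le1$, define $\psi_\kappa$ and $\phi_\kappa$ on $[0,\infty)$ by
$\psi_\kappa(0)=\phi_\kappa(0)=0$ and
\[
 \psi_\kappa'(t)=\begin{cases}t,&t\le\kappa,\\[2pt]
 \kappa^2/t,&t>\kappa,\end{cases}
 \qquad\qquad
 \phi_\kappa'(t)=\begin{cases}t,&t\le1-\kappa,\\[2pt]
 2-(1-\kappa^2)/t,&t>1-\kappa.\end{cases}
\]
Both functions are increasing.

\begin{theorem}\label{thm:master}
Under the assumptions of Section~\ref{sec-aux}, for every $0<\kappa\le1$,
\begin{equation}\label{master}
 \tau\psi_\kappa(|y_N|)\le\tau\phi_\kappa(|x_N|).
\end{equation}
\end{theorem}

\begin{proof}
Let $G=G_N$ be given by Proposition~\ref{prop:weights}, and write
$\widehat S=GSG^*$. We have $\norm{\widehat X_N}\le1$ and
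$-\widehat P\le\widehat X_N\le\widehat P$. Lemma~\ref{lem:huber} gives
$\frac12\norm{\widehat X_N}_2^2\le\ttau h(\widehat P)$. Inserting this in
$V_N(G)\ge0$, we get
\begin{equation}\label{terminal}
 \tfrac12\ttau(\widehat Y_N^2)+\ttau\big(2\widehat P-h(\widehat P)\big)+L(G)
 \le2\ttau(P).
\end{equation}

Put $\omega(t)=2t-\phi_\kappa(t)$. The function $t\mapsto t(2-h'(t))$ is
increasing, and its value at $t=1-\kappa$ is $1-\kappa^2$. It follows that
\[
 t\psi_\kappa'(t)=\min(t^2,\kappa^2),\qquad
 t\omega'(t)=\min\big(t(2-h'(t)),\,1-\kappa^2\big).
\]
In particular, $\psi_\kappa(t)\le t^2/2$ and $\omega(t)\le2t-h(t)$. Moreover,
Lemma~\ref{lem:det} applies to $\psi_\kappa$ with $c=\kappa^2$ and to $\omega$
with $c=1-\kappa^2$. Thus
\begin{align*}
 \ttau\psi_\kappa(|Y_N|)&\le\tfrac12\ttau(\widehat Y_N^2)+\kappa^2L(G),\\
 \ttau\omega(P)&\le\ttau\big(2\widehat P-h(\widehat P)\big)+(1-\kappa^2)L(G).
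\end{align*}
The sum of the right sides is the left side of \eqref{terminal}. Therefore
\[
 \ttau\psi_\kappa(|Y_N|)\le2\ttau(P)-\ttau\omega(P)=\ttau\phi_\kappa(|X_N|).
\]
This is \eqref{master} multiplied by $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $1<p<2$, and suppose first that we are in the setting of
Section~\ref{sec-aux}. For $F=\psi_\kappa$ and $F=\phi_\kappa$,
\[
 \int_0^\infty F(t/\lambda)\lambda^{p-1}\,d\lambda=\frac{t^p}{p}\,I(F),
 \qquad I(F)=\int_0^\infty F'(s)s^{-p}\,ds .
\]
We apply \eqref{master} to the martingale $(x_n/\lambda)$, multiply by
$\lambda^{p-1}$ and integrate. This gives
\[
 I(\psi_\kappa)\norm{y_N}_p^p\le I(\phi_\kappa)\norm{x_N}_p^p .
\]
Choose $\kappa=1/p$. Then $1-\kappa=1/q$ and $1-\kappa^2=(2-1/q)/q$, and we
compute
\begin{align*}
 I(\psi_\kappa)&=\frac{p^{p-2}}{2-p}+\frac{p^{p-2}}{p}
 =\frac{2p^{p-2}}{p(2-p)},\\
 I(\phi_\kappa)&=\frac{q^{p-2}}{2-p}+\frac{2q^{p-1}}{p-1}
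 -\frac{(2-1/q)q^{p-1}}{p}
 =\frac{2q^{p-1}}{p(2-p)}\Big(\frac{p-1}{p}+\frac{2-p}{p-1}\Big).
\end{align*}
The last bracket equals $1/(p(p-1))$. Hence
$I(\phi_\kappa)=(p-1)^{-p}I(\psi_\kappa)$, and
\[
 \norm{y_N}_p\le\frac1{p-1}\norm{x_N}_p=(p^*-1)\norm{x_N}_p .
\]

Density extends this to all $x_N\in L_p(\M)$, and convexity extends it to
$|\varepsilon_n|\le1$. If $\tau$ is only semifinite, choose projections
$e\in\M_1$ of finite trace increasing to $1$. Then $(ex_ne)$ is a martingale
for the filtration $(e\M_ne)$ of the finite algebra $e\M e$, and
$ex_ne\to x_n$ in $L_p(\M)$. So the inequality holds in general for $1<p<2$.

For $p=2$ it follows from orthogonality. For $p>2$ it follows by duality,
since the adjoint of $\sum_n\varepsilon_n(E_n-E_{n-1})$, where $E_0=0$, is an
operator of the same form. The statement on UMD constants is the case of the
algebra $L_\infty(\Omega)\overline\otimes\M$ with a filtration
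$L_\infty(\Omega,\mathcal F_n)\overline\otimes\M$. Sharpness holds already for
scalar martingales \cite{Bur84}.
\end{proof}

\begin{remark}
Take $\kappa=1$ in \eqref{master}. Since $\phi_1(t)=2t$ and
$\psi_1(\sqrt e)=1$, we obtain in the setting of Section~\ref{sec-aux}
\[
 \lambda\,\tau\big(1_{(\lambda,\infty)}(|y_N|)\big)\le2\sqrt e\,\norm{x_N}_1,
 \qquad\lambda>0 .
\]
This is the weak type estimate of \cite{Ran02} with the constant $2\sqrt e$.
We do not claim that this constant is optimal.
\end{remark}

\section{Operator Lipschitz functions}\label{sec-lip}

\subsection{Second order multipliers}
The following transference from martingales is the standard route to second
order Riesz transforms; compare \cite{BM03,BB07,GMS10}. We give a discrete
version, which needs only Theorem~\ref{main}.

\begin{proposition}\label{prop:second}
Let $c_1,\dots,c_d\in\C$ with $|c_j|\le1$. There are finite measures $\nu_n$
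on $\R^d$ with the following properties.
\begin{enumerate}
\item[(i)] The functions $m_n(\xi)=\int e^{it\cdot\xi}\,d\nu_n(t)$ satisfy
$|m_n|\le1$ and
\[
 \lim_{n\to\infty}m_n(\xi)=m(\xi):=\frac{c_1\xi_1^2+\dots+c_d\xi_d^2}{|\xi|^2},
 \qquad\xi\ne0 .
\]
\item[(ii)] For every strongly continuous group $(\alpha_t)_{t\in\R^d}$ of
isometries of $L_p(\M)$, the operator $\int\alpha_t\,d\nu_n(t)$ has norm at
most $p^*-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $N=n^2d$, and let $j(k)\in\{1,\dots,d\}$ be congruent to $k$ modulo $d$.
Let $Z_1,\dots,Z_N$ be independent centered Gaussian vectors, with $Z_k$
carried by the $j(k)$-th coordinate axis and of variance $1/n$. Let $\rho_k$
be the law of $\sqrt2(Z_1+\dots+Z_k)$, with $\rho_0=\delta_0$, and put
\[
 \nu_n=\sum_{k=1}^Nc_{j(k)}(\rho_{k-1}-\rho_k).
\]
The Fourier transforms of the $\rho_k$ are positive and decrease with $k$, so
$|m_n|\le1$. For $\xi\ne0$, summing a geometric series gives
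\[
 m_n(\xi)=\frac{1-e^{-n|\xi|^2}}{1-e^{-|\xi|^2/n}}
 \sum_{j=1}^dc_j\big(1-e^{-\xi_j^2/n}\big)e^{-(\xi_1^2+\dots+\xi_{j-1}^2)/n}.
\]
This proves (i).

For (ii), let $x\in L_p(\M)$, $S=Z_1+\dots+Z_N$ and $F=\alpha_Sx$. Let $F_k$
be the conditional expectation of $F$ given $Z_{k+1},\dots,Z_N$. Then
$F_N,F_{N-1},\dots,F_0$ is a martingale with values in $L_p(\M)$ and with last
term $F$. By Theorem~\ref{main}, the function
\[
 F'=\sum_{k=1}^Nc_{j(k)}(F_{k-1}-F_k)
\]
has norm at most $(p^*-1)\norm x_p$ in $L_p(\Omega;L_p(\M))$. With
$Q_k=\E\,\alpha_{Z_1+\dots+Z_k}$ we have
$F_k=\alpha_{Z_{k+1}+\dots+Z_N}Q_kx$. The vectors $Z_l$ are symmetric, so
\[
 \E\,\alpha_{-S}F_k=Q_k^2x=\int\alpha_tx\,d\rho_k(t).
\]
Thus $\int\alpha_tx\,d\nu_n(t)=\E\,\alpha_{-S}F'$, and (ii) follows from
Jensen's inequality.
\end{proof}

\subsection{Main result on operator Lipschitz functions}

\begin{proof}[Proof of Theorem~\ref{lipschitz}]
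We may assume that $\Lip(f)\le1$ and $f(0)=0$.

Suppose first that $A,B\in\M$ have finite spectra and $A-B\in L_p(\M)$. Let
$\lambda_0<\dots<\lambda_d$, with $d\ge1$, be points containing both spectra.
Write $A=\sum_k\lambda_ke_k$ and $B=\sum_k\lambda_ke_k'$ for the spectral
decompositions. Put
\[
 c_j=\frac{f(\lambda_j)-f(\lambda_{j-1})}{\lambda_j-\lambda_{j-1}},\qquad
 v_k=\big(\sqrt{\lambda_1-\lambda_0},\dots,\sqrt{\lambda_k-\lambda_{k-1}},
 0,\dots,0\big)\in\R^d ,
\]
with $v_0=0$. Then $|c_j|\le1$, and the function $m$ of
Proposition~\ref{prop:second} satisfies
\[
 m(v_k-v_l)=\frac{f(\lambda_k)-f(\lambda_l)}{\lambda_k-\lambda_l},
 \qquad k\ne l .
\]
Define $\alpha_tx=\sum_{k,l}e^{it\cdot(v_k-v_l)}e_kxe_l'$. This is
multiplication by a unitary on each side, hence an isometry of $L_p(\M)$.
Since $e_k(A-B)e_l'=(\lambda_k-\lambda_l)e_ke_l'$,
\[
 \int\alpha_t(A-B)\,d\nu_n(t)=\sum_{k\ne l}m_n(v_k-v_l)\,e_k(A-B)e_l'
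 \longrightarrow f(A)-f(B)
\]
in $L_p(\M)$. Proposition~\ref{prop:second}(ii) gives the inequality in this
case.

If $A,B\in L_p(\M)$, we apply this to $\sigma_n(A)$ and $\sigma_n(B)$, where
the $\sigma_n$ are simple functions with $|\sigma_n(t)|\le|t|$ and
$\sigma_n(t)\to t$, and use dominated convergence.

Now let $A,B$ act on a Hilbert space, with $B=A+K$ and $K\in\Sp$. We use that
the $\Sp$-norm is lower semicontinuous for weak operator convergence. If $A$
is bounded, compress $A$ and $B$ by finite rank projections increasing to $1$;
functions of the compressions converge strongly to $f(A)$ and $f(B)$. If $A$
is unbounded and $f$ is bounded, put $A_n=A1_{[-n,n]}(A)$. Then $A_n\to A$ and
$A_n+K\to B$ in the strong resolvent sense, so
$f(A_n)-f(A_n+K)\to f(A)-f(B)$ strongly. In general, put
$f_n(t)=f(\max(-n,\min(t,n)))$. Then $f_n(A)-f_n(B)$ converges to $f(A)-f(B)$
on the common domain of $A$ and $B$. This proves the inequality.

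To prove sharpness, fix $C<p^*-1$. The constant in \eqref{classical} is sharp
for real Paley--Walsh martingales starting from $0$ and real signs; see
\cite{Bur84} and \cite[Chapter 4]{HNVW16}. So there are $N$, signs
$\varepsilon_k=\pm1$ and a real function $F=\sum_{s\ne\emptyset}\widehat F(s)w_s$
on $\{-1,1\}^N$ such that
\[
 F'=\sum_{s\ne\emptyset}\varepsilon_{\max s}\widehat F(s)w_s
 \qquad\text{satisfies}\qquad\norm{F'}_p>C\norm F_p .
\]
Here $w_s$ is the Walsh function of $s\subset\{1,\dots,N\}$. The real
symmetric matrices $K=(\widehat F(s\triangle t))_{s,t}$ and
$K'=(\widehat{F'}(s\triangle t))_{s,t}$ have zero diagonal. Their eigenvalues
are the values of $F$ and $F'$, so $\norm{K'}_p>C\norm K_p$.

For $\Lambda>2$, put $\lambda_s=\sum_{k\in s}\Lambda^k$. Let $f$ be the
piecewise affine function, constant near $\pm\infty$, which interpolates the
values $f(\lambda_s)=\sum_{k\in s}\varepsilon_k\Lambda^k$. As
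$\Lambda\to\infty$,
\[
 \frac{f(\lambda_s)-f(\lambda_t)}{\lambda_s-\lambda_t}
 \longrightarrow\varepsilon_{\max(s\triangle t)}\quad(s\ne t),
 \qquad\text{and hence}\quad\Lip(f)\longrightarrow1 .
\]
Let $A=\operatorname{diag}(\lambda_s)$, and let $S$ be the self-adjoint matrix
with zero diagonal such that $i[S,A]=K$. Put $B=e^{i\delta S}Ae^{-i\delta S}$.
Then
\[
 \lim_{\Lambda\to\infty}\lim_{\delta\to0}
 \frac{\norm{f(B)-f(A)}_p}{\Lip(f)\norm{B-A}_p}
 =\lim_{\Lambda\to\infty}\frac{\norm{[S,f(A)]}_p}{\Lip(f)\norm K_p}
 =\frac{\norm{K'}_p}{\norm K_p}>C .\qedhere
\]
\end{proof}

\section{The Hilbert transform}\label{sec-hil}

\subsection{A subharmonic trace function}
In this subsection $1<p<2$, so that $\cot(\pi/2p^*)=\tan(\pi/2p)$. Put
\[
 g(x+iy)=\Rea\,(|x|+iy)^p ,
\]
with the principal branch of the power. This function is even, is harmonic off
the imaginary axis, and satisfies
\begin{equation}\label{g-lip}
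 |g(z)-g(w)|\le p\,|z-w|\,(|z|+|w|)^{p-1}.
\end{equation}
We use two published results. The first is Pichorides' inequality
\cite[Lemma 2.1]{Pic72}: there is $b_p>0$ such that
\begin{equation}\label{pichorides}
 b_p\,g(x+iy)\le\tan^p\Big(\frac\pi{2p}\Big)|x|^p-|y|^p,\qquad x,y\in\R .
\end{equation}
The second is Hein\"avaara's theorem \cite{Hei25}: for self-adjoint matrices
$A,B$ there are a positive measure $\mu$ and real functions $a,b\in L_p(\mu)$
such that
\begin{equation}\label{heinavaara}
 \norm{xA+yB}_p^p=\int|xa+yb|^p\,d\mu,\qquad x,y\in\R .
\end{equation}

For an $n\times n$ matrix $Z$ with eigenvalues $\lambda_1,\dots,\lambda_n$,
define
\[
 \Gamma(Z)=\sum_{j=1}^ng(\lambda_j).
\]
This is a continuous function of $Z$. The identity
\[
 g(z)=\frac p\pi\sin\frac{\pi p}2\int_0^\infty
 \log\Big|1+\frac{z^2}{t^2}\Big|\,t^{p-1}\,dt
\]
is elementary for $z>0$. It extends to $\Rea z>0$ by analytic continuation,
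and to all $z$ by continuity and evenness. So $\Gamma$ is an integral of the
functions $\log|\det(1+Z^2/t^2)|$ against a positive measure. Consequently,
$s\mapsto\Gamma(Z(s))$ is subharmonic whenever $Z(s)$ is holomorphic.

\begin{proposition}\label{prop:pich}
For self-adjoint matrices $A,B$,
\[
 b_p\,\Gamma(A+iB)\le\tan^p\Big(\frac\pi{2p}\Big)\norm A_p^p-\norm B_p^p .
\]
\end{proposition}

\begin{proof}
Let $a,b,\mu$ be as in \eqref{heinavaara}. On the half-plane $\Rea s\ge0$,
consider the continuous function
\[
 D(s)=\Gamma(sA+iB)-\int g(sa+ib)\,d\mu .
\]
For $\Rea s>0$, the number $sa+ib$ lies off the imaginary axis if $a\ne0$, and
it does not depend on $s$ if $a=0$. The integral is therefore harmonic, and
$D$ is subharmonic, in the open half-plane.

For $s=i\sigma$ with $\sigma$ real, the matrix $sA+iB$ is skew-adjoint. Since
$g(iy)=\cos(\pi p/2)|y|^p$, \eqref{heinavaara} gives
\[
 D(i\sigma)=\cos\frac{\pi p}2
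 \Big(\norm{\sigma A+B}_p^p-\int|\sigma a+b|^p\,d\mu\Big)=0 .
\]

Next let $|s|\to\infty$. Apply Gershgorin's theorem in an eigenbasis of $A$.
It shows that the eigenvalues of $sA+iB$ can be paired with those of $sA$ so
that paired eigenvalues are at a distance bounded independently of $s$. By
\eqref{g-lip},
\[
 \Gamma(sA+iB)=g(s)\norm A_p^p+O(|s|^{p-1}).
\]
By \eqref{g-lip} and H\"older's inequality, also
\[
 \int g(sa+ib)\,d\mu=g(s)\int|a|^p\,d\mu+O(|s|^{p-1}).
\]
The main terms agree by \eqref{heinavaara}, so $D(s)=O(|s|^{p-1})=o(|s|)$. The
Phragm\'en--Lindel\"of principle for a half-plane now gives $D\le0$. In
particular,
\[
 \Gamma(A+iB)\le\int g(a+ib)\,d\mu .
\]
We conclude by integrating \eqref{pichorides} and using \eqref{heinavaara}
once more.
\end{proof}

\subsection{Main result on the Hilbert transform}
We write $\widetilde u$ for the conjugate function of $u$ on $\T$, given by
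the multiplier $-i\sgn k$. Put $\gamma_p=\cot(\pi/2p^*)$.

\begin{proof}[Proof of Theorem~\ref{hilbert}]
Let $1<p<2$, and let $u$ be a trigonometric polynomial whose values are
self-adjoint matrices. Then $u+i\widetilde u$ is the boundary value of an
analytic polynomial $Z$, and $Z(0)=\int_\T u$ is self-adjoint. Subharmonicity
and Proposition~\ref{prop:pich} give
\[
 0\le b_p\,\Gamma(Z(0))\le b_p\int_\T\Gamma(u+i\widetilde u)
 \le\int_\T\big(\gamma_p^p\norm u_p^p-\norm{\widetilde u}_p^p\big).
\]
For a general matrix-valued trigonometric polynomial $u$, we apply this to
$\left(\begin{smallmatrix}0&u\\u^*&0\end{smallmatrix}\right)$, whose conjugate
function is
$\left(\begin{smallmatrix}0&\widetilde u\\\widetilde u^*&0\end{smallmatrix}\right)$.
By density, the Hilbert transform has norm at most $\gamma_p$ on
$L_p(\T;\Sp)$. The case $p>2$ follows by duality, and $p=2$ is trivial.
Equality holds already for scalar functions \cite{Pic72}. The norms on $\T$
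and on $\R$ coincide for every Banach space of values
\cite[Chapter 5]{HNVW16}.

Let $Z$ be a Volterra operator with $\Rea Z\in\Sp$, and let $\delta>0$. By
Ringrose's theorem \cite[Chapter 3]{Dav88}, there are orthogonal projections
$e_1,\dots,e_n$ with sum $1$ such that $e_jZe_k=0$ for $j>k$ and
$\norm{e_jZe_j}<\delta$ for all $j$. Put $W_t=\sum_je^{-ijt}e_j$ and
$u(t)=W_t(\Rea Z)W_t^*$. For $j\ne k$ we have
$e_j(\Ima Z)e_k=-i\sgn(k-j)\,e_j(\Rea Z)e_k$. Hence
\[
 \widetilde u(t)=W_tZ_\delta W_t^*,\qquad
 Z_\delta=\Ima Z-\sum_je_j(\Ima Z)e_j .
\]
The first part of the proof gives
$\norm{Z_\delta}_p\le\gamma_p\norm{\Rea Z}_p$. Since
$\norm{Z_\delta-\Ima Z}\le\delta$, letting $\delta\to0$ proves the inequality.

Its sharpness is due to Gohberg and Krein \cite{GK70}, and it can be seen as
follows. The functions which saturate Pichorides' constant have bounded means
and unbounded norms. So the constant is also saturated by real trigonometric
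polynomials $u$ with mean zero. For such $u$, the $n\times n$ Toeplitz matrix
$Z_n$ with symbol $u+i\widetilde u$ is nilpotent. By Szeg\H o's limit theorem,
$\norm{\Ima Z_n}_p/\norm{\Rea Z_n}_p\to\norm{\widetilde u}_p/\norm u_p$.
\end{proof}

\section{Quantum euclidean spaces}\label{sec-qes}

We use the notation of \cite[Section 2]{QX26}; see also \cite{MSX20}. The
algebra $L_\infty(\R^d_\theta)$ is generated by unitaries $U_\theta(\xi)$ with
\[
 U_\theta(\xi)U_\theta(\eta)=e^{\frac i2\langle\xi,\theta\eta\rangle}
 U_\theta(\xi+\eta).
\]
For a Schwartz function $f$, put $U_\theta(f)=\int f(\xi)U_\theta(\xi)\,d\xi$.
These elements are dense in $L_p(\R^d_\theta)$, and the trace satisfies
$\tau_\theta(U_\theta(f))=f(0)$ and
$\tau_\theta(U_\theta(g)^*U_\theta(f))=\int f\overline g$. The translations
$T_tU_\theta(\xi)=e^{it\cdot\xi}U_\theta(\xi)$ form a strongly continuous
group of isometries of $L_p(\R^d_\theta)$. Up to normalization,
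$L_p(\R^d_\theta)$ is $L_p(\R^k;\Sp)$ with $k=\dim\ker\theta$, or $L_p(\R^d)$
if $\theta=0$.

The norm of the Fourier multiplier with bounded symbol $m$ is the least
constant $N_{p,\theta}(m)$ such that
\[
 \Big|\int mf\overline g\,d\xi\Big|
 \le N_{p,\theta}(m)\norm{U_\theta(f)}_p\norm{U_\theta(g)}_q
\]
for all Schwartz functions $f,g$. For $\theta=0$ it is the usual multiplier
norm on $L_p(\R^d)$.

\begin{lemma}\label{lem:lower}
If $m$ is homogeneous of degree $0$ and smooth on $\R^d\setminus\{0\}$, then
$N_{p,\theta}(m)\ge N_{p,0}(m)$.
\end{lemma}

\begin{proof}
By duality we may assume that $p\ge2$. The dilation identity in
\cite[Section 2.1]{QX26} shows that $N_{p,\delta\theta}(m)$ does not depend on
$\delta>0$. Hence, for $f\in C_c^\infty(\R^d\setminus\{0\})$,
\[
 \norm{U_{\delta\theta}(mf)}_p\le N_{p,\theta}(m)\norm{U_{\delta\theta}(f)}_p .
\]
The elements $U_0(f)$ with such $f$ are dense in $L_p(\R^d)$. So it suffices
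to show that $\norm{U_{\delta\theta}(f)}_p\to\norm{U_0(f)}_p$ as $\delta\to0$.

We use a moment argument like the one in \cite[Section 6]{QX26}. For each
integer $k\ge1$, the number $\tau_{\delta\theta}(|U_{\delta\theta}(f)|^{2k})$
is the value at $0$ of an iterated twisted convolution. By dominated
convergence it tends to $\tau_0(|U_0(f)|^{2k})$. Moreover,
$\norm{U_{\delta\theta}(f)}\le\norm f_1$ and
$\norm{U_{\delta\theta}(f)}_2=\norm f_2$. Approximating $t^{p/2-1}$ by
polynomials, uniformly on $[0,\norm f_1^2]$, proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{riesz}]
For $\theta=0$, the stated norms are those found by Iwaniec and Martin
\cite{IM96} and by Geiss, Montgomery-Smith and Saksman \cite{GMS10}.
Lemma~\ref{lem:lower} thus gives both lower bounds.

For the upper bound on $R_1^2-R_2^2$, apply Proposition~\ref{prop:second} with
$\alpha_t=T_t$ and $(c_j)=(-1,1,0,\dots,0)$. We have
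$\int T_tU_\theta(f)\,d\nu_n(t)=U_\theta(m_nf)$, so
$N_{p,\theta}(m_n)\le p^*-1$. Dominated convergence gives
$N_{p,\theta}(m)\le p^*-1$.

Now let $m(\xi)=-i\xi_j/|\xi|$ and $X=L_p(\R^d_\theta)$. By
Theorem~\ref{hilbert} and Fubini's theorem, the Hilbert transform in any
direction has norm at most $\gamma_p$ on $L_p(\R^d;X)$. If $\omega$ is a
standard Gaussian vector in $\R^d$, then
\[
 \frac{\xi_j}{|\xi|}=\frac{\E\,[\omega_j\sgn(\xi\cdot\omega)]}{\E\,|\omega_j|}.
\]
Hence the classical Riesz transform $R_j^{\mathrm{cl}}$ has norm at most
$\gamma_p$ on $L_p(\R^d;X)$. We transfer this bound by de Leeuw's argument
\cite{dL65}. For Schwartz functions $f,g$, put
\[
 F(t)=e^{-\delta|t|^2/p}\,T_tU_\theta(f),\qquad
 F'(t)=e^{-\delta|t|^2/q}\,T_tU_\theta(g).
\]
Then
$\norm F_p\norm{F'}_q=(\pi/\delta)^{d/2}\norm{U_\theta(f)}_p\norm{U_\theta(g)}_q$.
Plancherel's theorem in $t$ gives
\[
 \int_{\R^d}\tau_\theta\big(F'(t)^*\,(R_j^{\mathrm{cl}}F)(t)\big)\,dt
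 =\Big(\frac\pi\delta\Big)^{d/2}\int_{\R^d}(m*k_\delta)\,f\overline g\,d\xi ,
\]
where $k_\delta$ is a centered Gaussian probability density whose variance
tends to $0$ with $\delta$. Therefore
$N_{p,\theta}(m*k_\delta)\le\gamma_p$. Letting $\delta\to0$ completes the
proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB07} R. Ba\~nuelos and K. Bogdan, \emph{L\'evy processes and Fourier
multipliers}, J. Funct. Anal. \textbf{250} (2007), 197--213.

\bibitem{BM03} R. Ba\~nuelos and P. J. M\'endez-Hern\'andez, \emph{Space-time
Brownian motion and the Beurling--Ahlfors transform}, Indiana Univ. Math. J.
\textbf{52} (2003), 981--990.

\bibitem{Bec75} W. Beckner, \emph{Inequalities in Fourier analysis}, Ann. of
Math. \textbf{102} (1975), 159--182.

\bibitem{BGM86} E. Berkson, T. A. Gillespie and P. S. Muhly, \emph{Abstract
spectral decompositions guaranteed by the Hilbert transform}, Proc. London
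Math. Soc. \textbf{53} (1986), 489--517.

\bibitem{Bou86} J. Bourgain, \emph{Vector-valued singular integrals and the
$H^1$-BMO duality}, Probability Theory and Harmonic Analysis, Dekker, 1986,
1--19.

\bibitem{Bur84} D. L. Burkholder, \emph{Boundary value problems and sharp
inequalities for martingale transforms}, Ann. Probab. \textbf{12} (1984),
647--702.

\bibitem{Bur88} D. L. Burkholder, \emph{Sharp inequalities for martingales and
stochastic integrals}, Ast\'erisque \textbf{157--158} (1988), 75--94.

\bibitem{CMPS14} M. Caspers, S. Montgomery-Smith, D. Potapov and F. Sukochev,
\emph{The best constants for operator Lipschitz functions on Schatten
classes}, J. Funct. Anal. \textbf{267} (2014), 3557--3579.

\bibitem{Cuc71} I. Cuculescu, \emph{Martingales on von Neumann algebras},
J. Multivariate Anal. \textbf{1} (1971), 17--27.

\bibitem{Dav88} K. R. Davidson, \emph{Nest Algebras}, Longman, 1988.

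\bibitem{dL65} K. de Leeuw, \emph{On $L_p$ multipliers}, Ann. of Math.
\textbf{81} (1965), 364--379.

\bibitem{FK86} T. Fack and H. Kosaki, \emph{Generalized $s$-numbers of
$\tau$-measurable operators}, Pacific J. Math. \textbf{123} (1986), 269--300.

\bibitem{FK52} B. Fuglede and R. V. Kadison, \emph{Determinant theory in
finite factors}, Ann. of Math. \textbf{55} (1952), 520--530.

\bibitem{GMS10} S. Geiss, S. Montgomery-Smith and E. Saksman, \emph{On
singular integral and martingale transforms}, Trans. Amer. Math. Soc.
\textbf{362} (2010), 553--575.

\bibitem{GK70} I. C. Gohberg and M. G. Krein, \emph{Theory and Applications of
Volterra Operators in Hilbert Space}, Amer. Math. Soc., 1970.

\bibitem{HS07} U. Haagerup and H. Schultz, \emph{Brown measures of unbounded
operators affiliated with a finite von Neumann algebra}, Math. Scand.
\textbf{100} (2007), 209--263.

\bibitem{Hei25} O. Hein\"avaara, \emph{Tracial joint spectral measures},
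Invent. Math. \textbf{239} (2025), 505--526.

\bibitem{HV00} B. Hollenbeck and I. E. Verbitsky, \emph{Best constants for the
Riesz projection}, J. Funct. Anal. \textbf{175} (2000), 370--392.

\bibitem{HNVW16} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis,
\emph{Analysis in Banach Spaces, Volume I}, Springer, 2016.

\bibitem{IM96} T. Iwaniec and G. Martin, \emph{Riesz transforms and related
singular integrals}, J. Reine Angew. Math. \textbf{473} (1996), 25--57.

\bibitem{JOW18} Y. Jiao, A. Os\k{e}kowski and L. Wu, \emph{Inequalities for
noncommutative differentially subordinate martingales}, Adv. Math.
\textbf{337} (2018), 216--259.

\bibitem{JX05} M. Junge and Q. Xu, \emph{On the best constants in some
non-commutative martingale inequalities}, Bull. London Math. Soc. \textbf{37}
(2005), 243--253.

\bibitem{MSX20} E. McDonald, F. Sukochev and X. Xiong, \emph{Quantum
differentiability on noncommutative Euclidean spaces}, Comm. Math. Phys.
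\textbf{379} (2020), 491--542.

\bibitem{NR11} S. Neuwirth and \'E. Ricard, \emph{Transfer of Fourier
multipliers into Schur multipliers and sumsets in a discrete group}, Canad. J.
Math. \textbf{63} (2011), 1161--1187.

\bibitem{Ose12} A. Os\k{e}kowski, \emph{Sharp Martingale and Semimartingale
Inequalities}, Birkh\"auser, 2012.

\bibitem{Pic72} S. K. Pichorides, \emph{On the best values of the constants in
the theorems of M. Riesz, Zygmund and Kolmogorov}, Studia Math. \textbf{44}
(1972), 165--179.

\bibitem{PX97} G. Pisier and Q. Xu, \emph{Non-commutative martingale
inequalities}, Comm. Math. Phys. \textbf{189} (1997), 667--698.

\bibitem{PS11} D. Potapov and F. Sukochev, \emph{Operator-Lipschitz functions
in Schatten--von Neumann classes}, Acta Math. \textbf{207} (2011), 375--389.

\bibitem{QX26} H. Qiu and X. Xiong, \emph{Noncommutative sharp
Hausdorff--Young inequalities}, arXiv:2609.10424.

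\bibitem{Ran02} N. Randrianantoanina, \emph{Non-commutative martingale
transforms}, J. Funct. Anal. \textbf{194} (2002), 181--212.

\bibitem{WY26} J. Wu and F. Yang, \emph{Sharp Hausdorff--Young inequalities
for solvable and semisimple Lie groups}, arXiv:2611.02597.

\end{thebibliography}
\end{document}
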